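\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[margin=1in]{geometry}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\begin{center}
{\Large\bf Polynomial-Size Secret Sharing for\\[3pt] All Weighted Threshold Structures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Weighted threshold secret sharing is studied, in which each of $K$ participants has a nonnegative weight, and a set of participants is qualified exactly when its total weight reaches a threshold. These are the access structures that can be realized over a single-antenna Gaussian broadcast channel. Whether they all admit information theoretically secure schemes with shares of polynomial size has been a long-standing question, for which the best bound was $K^{O(\log K)}$. The question is answered here in the affirmative. Every weighted threshold structure is shown to have a perfect linear scheme in which each share consists of $O(K^5\log^3K)$ field elements, whatever the weights are. The scheme is explicit and efficient. It is obtained by showing that a weighted threshold is equivalent to connectivity in a small undirected network whose edges are controlled by thresholds with small weights. The same approach yields monotone contact networks of polynomial size for weighted thresholds, and reduces their monotone formula depth from $O(\log^2K)$ to $O(\log K\log\log K)$. As an application, the secret sharing capacity of every weighted threshold structure over parallel noisy links is determined to within a factor polynomial in $K$.
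\end{abstract}

\section{Introduction}

In a secret sharing scheme, a dealer hands shares to $K$ participants so that the qualified sets can reconstruct a secret while all other sets learn nothing about it. When the participants do not have equal standing, as in voting by shareholders or by stake, the natural rule gives participant $i$ a weight $w_i$ and declares a set qualified if its total weight is at least $T$. Shamir \cite{Shamir} already considered this rule and proposed to give participant $i$ a total of $w_i$ shares of an ordinary threshold scheme. The share size is then proportional to the weight, which is exponential in the number of bits that describe it. Rescaling does not help, because some weighted thresholds require integer weights of magnitude $2^{\Omega(K\log K)}$ \cite{Hastad}.

Zou, Liang, Lai and Shamai \cite{ZLLS} proposed to treat secret sharing as communication over a compound wiretap channel \cite{LKPS}, with the aim of handling access structures for which algebraic constructions are hard to find. Weighted thresholds are the basic test of this program. Signal-to-noise ratios add when participants pool their observations, so the structures that the single-antenna Gaussian channel of \cite{ZLLS} realizes are exactly the weighted thresholds. However, the rate can be exponentially small in $K$ (see Section~\ref{sec:gauss}). This raises the question of whether a dealer who can address the participants separately is able to do fundamentally better, that is, whether every weighted threshold can be realized with shares of polynomial size.

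To the best of our knowledge, the strongest previous result is that of Beimel and Weinreb \cite{BW}. They constructed monotone circuits of polynomial size, unbounded fan-in and depth $O(\log K)$ for weighted thresholds. This gives perfect schemes with shares of size $K^{O(\log K)}$, and schemes with polynomial shares under computational assumptions. The information theoretic question remained open; see the survey \cite{Beimel}. Other studies have restricted or relaxed the problem. The ideal weighted structures were characterized in \cite{BTW}. Wiretap codes were used in \cite{BHS} to obtain short shares when there is a gap between the privacy and reconstruction thresholds, and in \cite{FG} the structure was replaced by a nearby one with smaller weights. In circuit complexity, large weights can be simulated by majority gates in constant depth if negations are allowed \cite{GHR}, but not by monotone circuits of constant depth and polynomial size \cite{COS}.

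In this paper, we show that \emph{every weighted threshold structure has a perfect linear secret sharing scheme with shares of polynomial size} (Theorem~\ref{thm:scheme}). The threshold is exact, the weights are arbitrary, and no computational assumption is made. The result holds already for a one-bit secret.

Our starting point is the observation, which also underlies \cite{BW}, that the carries in a sum of $K$ binary numbers are at most about $K$. Reaching the threshold is therefore equivalent to the existence of a \emph{directed} path in a small graph of carries. This alone does not give short shares, since directed connectivity requires monotone contact networks, and linear schemes over the reals, of size $K^{\Omega(\log K)}$ \cite{Potechin,RPRC}. In contrast, \emph{undirected} connectivity has an ideal scheme, due to Benaloh and Rudich (see \cite{Beimel}). The main challenge is thus to make it harmless to traverse an edge backwards. Our contribution here is a network whose vertices record the \emph{sum of all carries so far}, together with two monotone tests on each edge. These tests confine a non-qualified set to a single path, in both directions, and that path does not reach the sink. The use of a count to force monotone or nondeterministic claims to be exact is reminiscent of the treatment of slice functions in \cite{Berkowitz} and of inductive counting \cite{Immerman,Szelepcsenyi}.

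We then derive two further results. First, weighted thresholds have monotone contact networks of polynomial size, and monotone formulas of size $K^{O(\log\log K)}$, which improves the bound $K^{O(\log K)}$ of \cite{BW}. Second, for weighted thresholds over parallel noisy links, the pairwise upper bound of \cite{ZLLS} is within a polynomial factor of the secret sharing capacity.

Section~\ref{sec:model} presents the model and its relation to the Gaussian broadcast channel. Section~\ref{sec:network} describes the network and states the main results, whose proofs are in the appendices. Section~\ref{sec:app} applies them to broadcast channels, and Section~\ref{sec:con} lists the questions that remain open.

\section{Weighted Secret Sharing and Information Theoretic Secrecy}\label{sec:model}

This section defines the problem and explains how it arises from the channel model of \cite{ZLLS}.

\subsection{Model of Weighted Secret Sharing}

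Let $\cP=\{1,\ldots,K\}$ be the set of participants. Given real weights $w_1,\ldots,w_K\ge0$, write $w(A)=\sum_{i\in A}w_i$. For a threshold $0<T\le w(\cP)$, the \emph{weighted threshold structure} is
\[
\cA=\{A\subseteq\cP:\ w(A)\ge T\}.
\]
The sets in $\cA$ are \emph{qualified}, and all other sets are \emph{non-qualified}.

\begin{definition}
A \emph{perfect scheme} for $\cA$ is a randomized map from a secret $W$ to shares $(X_1,\ldots,X_K)$ such that
\begin{enumerate}
\item for every $A\in\cA$, the shares $X_A=(X_i)_{i\in A}$ determine $W$;
\item for every $B\notin\cA$, the distribution of $X_B$ is the same for all values of $W$.
\end{enumerate}
The scheme is \emph{linear} over a finite field $\F$ if $W\in\F$ and every share is a linear function of $W$ and of independent uniform elements of $\F$.
\end{definition}

By a classical result of threshold logic \cite{Muroga}, every such structure can be represented with nonnegative integer weights and an integer threshold $T\le2^{O(K\log K)}$. A weight larger than $T$ can be lowered to $T$. Hence we assume from now on that the weights are integers with $w_i\le T$, and we let
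\[
L=\lfloor\log_2T\rfloor+1
\]
be the bit length of the threshold. The representation can always be chosen so that $L=O(K\log K)$.

\subsection{Connection to Gaussian Broadcast Channels}\label{sec:gauss}

In the Gaussian model of \cite{ZLLS}, the dealer transmits $X$ with power $P$, and participant $i$ observes $X+Z_i$, where the noises are independent with variances $N_i$. A set $A$ that pools its outputs sees a Gaussian channel with signal-to-noise ratio $P\lambda(A)$, where $\lambda(A)=\sum_{i\in A}1/N_i$. Let $\lambda_1$ be the minimum of $\lambda$ over the qualified sets, and let $\lambda_0$ be its maximum over the non-qualified sets. The secret sharing capacity is \cite{LKPS,ZLLS}
\begin{equation}\label{eq:gauss}
\max\left\{0,\ \frac12\log\frac{1+P\lambda_1}{1+P\lambda_0}\right\}.
\end{equation}
It is positive exactly when the access structure is a weighted threshold with weights $1/N_i$.

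Suppose that $\lambda_1=(1+\gamma)\lambda_0$ with $\gamma,\lambda_0>0$. Then \eqref{eq:gauss} is at most $\frac12\log(1+\gamma)$. Moreover, the integer weights $\lfloor 2K/(\gamma\lambda_0N_i)\rfloor$ represent the same structure with threshold $\lfloor2K/\gamma\rfloor+1$. For the structures of \cite{Hastad}, every integer threshold is at least $2^{\Omega(K\log K)}$. Their single-antenna capacity is therefore $2^{-\Omega(K\log K)}$, for every power and every choice of the noise variances. We will see that one private link of unit capacity to each participant always supports a rate $K^{-O(1)}$.

\section{Weighted Thresholds via Undirected Connectivity}\label{sec:network}

In this section, we first construct a network from the binary digits of the weights. We then show that it characterizes the access structure, and we deduce the bound on the share size.

\subsection{Network Model}\label{sec:netmodel}

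Add a dummy weight $w_0=2^L-T$, which is counted in every set. Then $A$ is qualified if and only if $w_0+w(A)\ge2^L$. Expand the weights in binary, most significant digit first:
\[
w_i=\sum_{j=1}^Lb_{ij}2^{L-j},\qquad b_{ij}\in\{0,1\},\qquad i=0,1,\ldots,K,
\]
and set $b_{ij}=0$ for $j>L$. Let $t=\lceil\log_2(K+1)\rceil$, so that $K<2^t\le2K$. For $A\subseteq\cP$ and $j\ge1$, define
\begin{equation}\label{eq:stats}
c_j(A)=b_{0j}+\sum_{i\in A}b_{ij},\qquad
C_j(A)=\sum_{k=1}^jc_k(A),\qquad
G_j(A)=\sum_{k=1}^t2^{t-k}c_{j+k}(A).
\end{equation}
Here $c_j$ counts the ones in column $j$, and $C_j$ counts the ones in the first $j$ columns. The quantity $G_j$ is the value of the $t$ columns that follow column $j$. Each of these is a constant plus a weighted count of the participants in $A$, with \emph{small} nonnegative integer weights. The weights are at most $L$ in $C_j$ and less than $2K$ in $G_j$.

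The network is an undirected graph. Its vertices are a \emph{sink} and the pairs of integers
\[
(j,I),\qquad 1\le j\le L,\qquad 2\le I\le K(L-1)+2.
\]
The \emph{source} is $(1,2)$. The edges are the following.
\begin{itemize}
\item For $j<L$ and $u\in\{0,1,\ldots,K\}$, the edge $e(j,I,u)$ joins $(j,I)$ and $(j+1,I+u)$, whenever both are vertices.
\item For $j=L$ and $u=0$, the edge $e(L,I,0)$ joins $(L,I)$ and the sink.
\end{itemize}
There are at most $K(K+1)L^2$ edges.

\begin{definition}
The edge $e(j,I,u)$ is \emph{open} for a set $A$ if both of the following tests are passed:
\begin{align}
C_j(A)&\ge I-u,\label{eq:test1}\\
G_j(A)&\ge2^tu-K.\label{eq:test2}
\end{align}
\end{definition}

\subsection{Main Results}

The following theorem shows that the network computes the weighted threshold.

\begin{theorem}\label{thm:network}
A set $A$ is qualified if and only if the source and the sink are connected by edges that are open for $A$.
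\end{theorem}
\begin{proof}
See Appendix~\ref{app:network}.
\end{proof}

We briefly explain the idea. The label $u$ is a claim about the carry that column $j$ must receive from the later columns for the threshold to be reached. The label $I$ accumulates these claims. A qualified set can follow its true carries to the sink. For a non-qualified set, test \eqref{eq:test2} prevents the claim from being too large. If one endpoint of the edge has the true value of $I$, then test \eqref{eq:test1} prevents the claim from being too small. This holds for \emph{either} endpoint, which is why the edges need not be directed.

Both tests are thresholds with small weights, for which Shamir's scheme is efficient. This leads to our main result.

\begin{theorem}\label{thm:scheme}
Let $\cA$ be a weighted threshold structure on $K$ participants whose threshold has $L$ bits, and let $\F$ be a finite field with $|\F|>K\max\{L,2K\}$. Then $\cA$ has a perfect linear scheme over $\F$ in which each share consists of at most
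\begin{equation}\label{eq:size}
K(K+1)L^2(L+2K)
\end{equation}
field elements. Given the integer weights, sharing and reconstruction take a number of field operations polynomial in $K$ and $L$.

In particular, every weighted threshold structure, with arbitrary real weights, has a perfect linear scheme with $O(K^5\log^3K)$ field elements per share. A one-bit secret can be shared with $O(K^5\log^4K)$ bits per share.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:scheme}.
\end{proof}

\begin{remark}
A polynomial overhead is necessary, by the argument of Csirmaz \cite{Csirmaz}. Let $T=m=2^r-1$. Take a set $D$ of $r$ participants with weights $1,2,\ldots,2^{r-1}$, and participants $1,\ldots,m$ with weight one. Let $D_j\subseteq D$ have weight $m-j$. Since $D$ is qualified, every perfect scheme satisfies
\[
H(X_D)\ge\sum_{j=1}^mI(X_D;X_j\,|\,X_1,\ldots,X_{j-1})
\ge\sum_{j=1}^mI(W;X_j\,|\,X_{D_j},X_1,\ldots,X_{j-1})=mH(W).
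\]
As $K=m+r$, some share is $\Omega(K/\log K)$ times as long as the secret.
\end{remark}

Theorem~\ref{thm:network} also has a consequence that does not involve fields. A \emph{monotone contact network} is an undirected graph whose edges are labeled by participants. It accepts $A$ if the edges with labels in $A$ connect the source to the sink.

\begin{corollary}\label{cor:contact}
Every weighted threshold structure is accepted by a monotone contact network of size $K^{O(1)}$. Consequently, a secret from any finite abelian group can be shared perfectly with $K^{O(1)}$ group elements per share, using only additions and subtractions.
\end{corollary}
\begin{proof}
Each of the tests \eqref{eq:test1} and \eqref{eq:test2} is an unweighted threshold of $K^{O(1)}$ repeated variables. It therefore has a monotone formula of polynomial size \cite{Valiant}. Replace each edge by the series-parallel network of the conjunction of its two formulas. Edges that are always open are contracted, and edges that are never open are deleted. The second statement follows from the Benaloh--Rudich scheme \cite{Beimel}, which is the first step of the construction in Appendix~\ref{app:scheme}.
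\end{proof}

We next consider monotone formulas, with AND and OR gates of fan-in two. The circuits of \cite{BW} give formulas of depth $O(\log^2K)$, and so does a generic simulation of the network in Corollary~\ref{cor:contact}. The structure of the carries allows a much smaller depth.

\begin{theorem}\label{thm:formula}
Every weighted threshold function of $K$ variables has a monotone formula of depth $O(\log K\log\log K)$, and hence of size $K^{O(\log\log K)}$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:formula}.
\end{proof}

\section{Application to Secret Sharing over Broadcast Channels}\label{sec:app}

We now return to the setting of \cite{ZLLS}. The dealer uses a memoryless broadcast channel $n$ times. A rate $R$ is achievable if a uniform secret of $nR$ bits can be decoded by every qualified set with vanishing error probability, while $\frac1nI(W;Y_B^n)\to0$ for every non-qualified set $B$. The secret sharing capacity $C_s$ is the supremum of the achievable rates.

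Suppose that the channel consists of parallel links. The input is $(X_1,\ldots,X_K)$, and participant $i$ observes $X_i$ through an independent discrete memoryless channel of capacity $\kappa_i$. Define
\[
\Gamma=\min_{A\in\cA,\ B\notin\cA}\ \sum_{i\in A\setminus B}\kappa_i .
\]
This is the bound obtained, as in \cite[Theorem~1]{ZLLS}, by considering one qualified and one non-qualified set at a time. Let $\sigma_K=O(K^5\log^3K)$ be the bound of Theorem~\ref{thm:scheme} on the number of field elements per share.

\begin{corollary}\label{cor:channel}
For every weighted threshold structure and all parallel links,
\[
\frac{\Gamma}{K\sigma_K}\le C_s\le\Gamma .
\]
If all links have unit capacity, then $C_s\ge1/\sigma_K$.
\end{corollary}
\begin{proof}
For $A\in\cA$ and $B\notin\cA$, Fano's inequality and the secrecy requirement give
\[
nR\le I(W;Y_A^n)-I(W;Y_B^n)+o(n)\le I(W;Y^n_{A\setminus B}\,|\,Y_B^n)+o(n)\le n\sum_{i\in A\setminus B}\kappa_i+o(n).
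\]
This proves the upper bound.

For the lower bound, assume that $\Gamma>0$ and let $Z=\{i:\kappa_i<\Gamma/K\}$. If $A$ is qualified, then so is $A\setminus Z$. Otherwise the pair $(A,A\setminus Z)$ would have a sum smaller than $\Gamma$. Share the secret symbol by symbol using Theorem~\ref{thm:scheme}, and send each participant outside $Z$ its share with a channel code for its link. This is reliable if $\sigma_KR<\Gamma/K$, or if $\sigma_KR<1$ when all links have unit capacity. The outputs of a non-qualified set depend only on its own shares and on independent noise, so they are independent of the secret.
\end{proof}

The same conclusion applies to a dealer with $K$ antennas and an invertible channel matrix, when the noises at the participants are independent. Inverting the matrix creates parallel Gaussian links, and every weighted threshold can be realized at a $1/\sigma_K$ fraction of the capacity of the weakest one. This is in contrast to the rate $2^{-\Omega(K\log K)}$ of Section~\ref{sec:gauss}.

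\section{Conclusion}\label{sec:con}

We have shown that all weighted threshold structures admit perfect linear secret sharing with shares of polynomial size. The construction turns the propagation of carries into an undirected connectivity problem with small-weight tests. It also determines the capacity of these structures over parallel links up to a polynomial factor.

Several questions are not settled here. The worst-case ratio of share size to secret size for weighted thresholds lies between $\Omega(K/\log K)$ and $O(K^5\log^3K)$, and we do not know the exponent. We also do not know whether the factor $\log\log K$ in Theorem~\ref{thm:formula} can be removed, that is, whether weighted thresholds have monotone formulas of polynomial size. Finally, the method relies on the arithmetic of carries, and it gives no new bound for general access structures.

\vspace{0.3in}
\appendix
\noindent{\Large\bf Appendix}

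\section{Proof of Theorem~\ref{thm:network}}\label{app:network}

\subsection{Preliminaries}

For a set $A$, define the \emph{deficits} $\delta_j=\delta_j(A)$ by
\begin{equation}\label{eq:deficit}
\delta_0=1,\qquad\delta_j=2\delta_{j-1}-c_j(A),\quad j\ge1.
\end{equation}
Unrolling the recursion over the first $L$ steps, and over the $t$ steps after step $j$, gives
\begin{equation}\label{eq:unroll}
\delta_L=2^L-w_0-w(A)=T-w(A),\qquad G_j(A)=2^t\delta_j-\delta_{j+t}.
\end{equation}

\begin{lemma}\label{lem:carry}
\begin{enumerate}
\item[(a)] If $A$ is non-qualified, then $\delta_j\ge1$ for all $j\ge0$. In particular, $G_j(A)<2^t\delta_j$.
\item[(b)] If $A$ is qualified, let $u_j=\max\{\delta_j,0\}$. Then $u_0=1$, $0\le u_j\le K$ for all $j$, and $u_j=0$ for $j\ge L$. Moreover, for all $j\ge1$,
\begin{equation}\label{eq:claims}
c_j(A)\ge2u_{j-1}-u_j,\qquad G_j(A)\ge2^tu_j-K.
\end{equation}
\end{enumerate}
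\end{lemma}

\begin{proof}
Since $0\le c_j(A)\le K+1$, the recursion \eqref{eq:deficit} shows that
\[
\delta_{j-1}\le0\ \Longrightarrow\ \delta_j\le0,\qquad\qquad
\delta_{j-1}\ge K+1\ \Longrightarrow\ \delta_j\ge K+1.
\]

(a) Here $\delta_L\ge1$ by \eqref{eq:unroll}. The first implication gives $\delta_j\ge1$ for $j\le L$. For $j>L$ we have $c_j=0$, so $\delta_j=2\delta_{j-1}\ge1$. The bound on $G_j$ follows from \eqref{eq:unroll}.

(b) Here $\delta_L\le0$. The first implication gives $u_j=0$ for $j\ge L$, and the second gives $\delta_j\le K$ for $j\le L$. If $u_{j-1}=0$, the first inequality in \eqref{eq:claims} is trivial. Otherwise $u_{j-1}=\delta_{j-1}$, and $c_j=2u_{j-1}-\delta_j\ge2u_{j-1}-u_j$. Hence
\[
G_j(A)\ge\sum_{k=1}^t2^{t-k}(2u_{j+k-1}-u_{j+k})=2^tu_j-u_{j+t}\ge2^tu_j-K.\qedhere
\]
\end{proof}

\subsection{Main Proof}

\emph{Qualified sets.} Let $A$ be qualified, let $u_j$ be as in Lemma~\ref{lem:carry}(b), and put
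\[
I_j=2+\sum_{k=1}^{j-1}u_k,\qquad1\le j\le L.
\]
Each $(j,I_j)$ is a vertex, and $(1,I_1)$ is the source. Since $u_L=0$, the edges $e(j,I_j,u_j)$ for $j=1,\ldots,L$ form a path from the source to the sink. They pass test \eqref{eq:test2} by \eqref{eq:claims}. They pass test \eqref{eq:test1} because
\[
C_j(A)\ge\sum_{k=1}^j(2u_{k-1}-u_k)=2u_0+\sum_{k=1}^{j-1}u_k-u_j=I_j-u_j.
\]

\emph{Non-qualified sets.} Let $A$ be non-qualified, and put $J_j=C_j(A)+\delta_j$. By \eqref{eq:deficit},
\begin{equation}\label{eq:J}
J_1=2,\qquad J_{j+1}=C_j(A)+2\delta_j=J_j+\delta_j.
\end{equation}
Let $\cC$ be the set of vertices of the form $(j,J_j)$. It contains the source but not the sink. We show that no open edge has exactly one endpoint in $\cC$.

Let $e(j,I,u)$ be open for $A$, and put $d=\delta_j-u$. Test \eqref{eq:test2} and Lemma~\ref{lem:carry}(a) give
\[
2^tu-K<2^t\delta_j.
\]
Since $K<2^t$, this implies $u<\delta_j+1$, so $d\ge0$. Test \eqref{eq:test1} reads $I-u\le J_j-\delta_j$. Together with \eqref{eq:J}, it gives
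\begin{equation}\label{eq:key}
I\le J_j-d,\qquad I+u\le J_{j+1}-2d.
\end{equation}

Suppose that $j<L$ and that an endpoint of the edge is in $\cC$, that is, $I=J_j$ or $I+u=J_{j+1}$. In either case \eqref{eq:key} forces $d=0$. Then $u=\delta_j=J_{j+1}-J_j$, so both endpoints are in $\cC$.

If $j=L$, then $u=0$ and $d=\delta_L\ge1$. By \eqref{eq:key} we have $I<J_L$, so neither endpoint is in $\cC$.

Hence the source is not connected to the sink, which completes the proof.

\section{Proof of Theorem~\ref{thm:scheme}}\label{app:scheme}

We combine the Benaloh--Rudich scheme for connectivity with Shamir's scheme for the tests.

\emph{Sharing.} Let $W\in\F$ be the secret. All random choices below are uniform and independent.
\begin{enumerate}
\item Assign the value $r_v=W$ to the source, $r_v=0$ to the sink, and a random $r_v\in\F$ to every other vertex $v$.
\item Order the endpoints $v,v'$ of each edge $e$ arbitrarily. Choose $\rho_{e,1}\in\F$ at random, and define $\rho_{e,2}$ by
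\begin{equation}\label{eq:edge}
\rho_{e,1}+\rho_{e,2}=r_v-r_{v'}.
\end{equation}
\item Share $\rho_{e,1}$ according to test \eqref{eq:test1}, and $\rho_{e,2}$ according to test \eqref{eq:test2}, as follows. After the contribution of $w_0$ is moved to the right-hand side, a test has the form $\sum_{i\in A}a_i\ge\theta$ with integers $a_i\ge0$ and $\theta$. If $\theta\le0$, give the value to every participant. Otherwise, choose a random polynomial of degree less than $\theta$ whose constant term is the value. Give participant $i$ its evaluations at $a_i$ points, where all the points are distinct and nonzero.
\end{enumerate}
The field contains enough points, because $\sum_ia_i\le K\max\{L,2K\}$. The scheme is linear. For each edge, a participant receives at most $L$ elements for the first test and at most $2K$ for the second. Multiplying by the number of edges gives \eqref{eq:size}.

\emph{Reconstruction.} A qualified set $A$ recovers $\rho_{e,1}$ and $\rho_{e,2}$ for every edge that is open for $A$, by interpolation. By \eqref{eq:edge}, it knows the difference of the vertex values across each such edge. Summing these differences along the path of Appendix~\ref{app:network} gives $W$. Both procedures take polynomially many field operations.

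\emph{Secrecy.} Let $B$ be non-qualified, and let $\cC$ be the connected component of the source in the graph of edges that are open for $B$. By Theorem~\ref{thm:network}, the sink is not in $\cC$. Fix $\Delta\in\F$. We transform any outcome of the dealer's choices for the secret $W$ into an outcome for the secret $W+\Delta$.

First add $\Delta$ to $r_v$ for every $v\in\cC$. This preserves \eqref{eq:edge} except on the edges with exactly one endpoint in $\cC$. Such an edge $e$ is not open for $B$. Fix a test $k\in\{1,2\}$ of $e$ that $B$ fails, and restore \eqref{eq:edge} by adding $\pm\Delta$ to $\rho_{e,k}$. For this test we have $\theta\ge1$, and $B$ holds at most $\theta-1$ evaluations. Hence there is a fixed polynomial of degree less than $\theta$ that equals one at zero and vanishes at all the points of $B$. Add $\pm\Delta$ times this polynomial to the polynomial used for $\rho_{e,k}$.

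This transformation is a translation by a fixed vector. It is therefore a bijection between the equally likely outcomes for $W$ and those for $W+\Delta$. It does not change any share of $B$. Thus the distribution of $X_B$ does not depend on the secret.

Finally, the bounds for arbitrary real weights follow by taking $L=O(K\log K)$ and a field of size $K^{O(1)}$.

\section{Proof of Theorem~\ref{thm:formula}}\label{app:formula}

We first recall two known results and reduce the theorem to a search problem. We then give a protocol for that problem. Throughout, $L=O(K\log K)$.

\subsection{Preliminaries}

In the monotone Karchmer--Wigderson game for $\cA$, Alice holds a qualified set $A$, Bob holds a non-qualified set $B$, and they must agree on a participant in $A\setminus B$. The minimum depth of a monotone formula for $\cA$ equals the deterministic communication complexity of this game \cite{KW}. Unweighted thresholds of $N$ variables have monotone formulas of depth $O(\log N)$ \cite{Valiant}.

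\begin{lemma}\label{lem:sum}
Suppose that Alice and Bob hold vectors $x$ and $y$ of $K^{O(1)}$ nonnegative integers, each at most $K^{O(1)}$, and that $\sum_rx_r>\sum_ry_r$. Then they can find an index $r$ with $x_r>y_r$ using $O(\log K)$ bits.
\end{lemma}
\begin{proof}
Alice announces $\sum_rx_r$. The players write their entries in unary and play the game for the unweighted threshold with that value.
\end{proof}

By Lemma~\ref{lem:sum}, the players can finish the game with $O(\log K)$ further bits once they know an index $j$ with $c_j(A)>c_j(B)$ or $G_j(A)>G_j(B)$. For $0\le j\le L$, define
\[
u_j=\max\{\delta_j(A),0\},\qquad v_j=\min\{\delta_j(B),K+1\},
\]
\[
U_j=\sum_{k=1}^ju_k,\qquad V_j=\sum_{k=1}^jv_k,\qquad D_j=V_j-U_j.
\]
Alice knows the $U_j$ and Bob knows the $V_j$. They can evaluate any single $D_j$ exactly with $O(\log K)$ bits. Note that $D_0=0$, $u_0=v_0=1$ and $u_L=0<v_L$. Call a pair $m<m'$ a \emph{descent} if $D_m>D_{m'}$. Call an index $j$ a \emph{crossing} if $D_{j-1}=0\ne D_j$.

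\begin{lemma}\label{lem:finish}
Given a descent or a crossing, the players can finish the game with $O(\log K)$ bits.
\end{lemma}
\begin{proof}
For a descent, $\sum_{m<k\le m'}u_k>\sum_{m<k\le m'}v_k$. By Lemma~\ref{lem:sum}, the players find $k$ with $u_k>v_k$. Then $v_k<K$, so $v_k=\delta_k(B)$. Lemma~\ref{lem:carry} gives
\[
G_k(A)\ge2^tu_k-K>2^t\delta_k(B)>G_k(B).
\]

For a crossing $j$, the players evaluate $D_j$, and also $D_{j-2}$ if $j\ge2$. If $D_j<0$, then $(j-1,j)$ is a descent. If $D_{j-2}>0$, then $(j-2,j-1)$ is a descent. If $D_{j-2}<0$, then $(0,j-2)$ is a descent. In the remaining case, $u_{j-1}=v_{j-1}$ and $u_j<v_j$. Then $v_{j-1}\le K$, so $v_{j-1}=\delta_{j-1}(B)$, and
\[
c_j(A)\ge2u_{j-1}-u_j>2\delta_{j-1}(B)-\delta_j(B)=c_j(B).\qedhere
\]
\end{proof}

\subsection{Main Proof}

It suffices to find a descent or a crossing with $O(\log K\log\log K)$ bits. A plain binary search would spend $O(\log K)$ bits at each step. Instead, we compare only a few leading bits, as in \cite{BH}, and correct errors by backtracking, in the spirit of noisy binary search \cite{FRPU}.

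The players first evaluate $D_L$. If $D_L\le0$, then $D_{L-1}=D_L-v_L<0$, and $(0,L-1)$ is a descent. So assume that $0<D_L<2^{s_0}$, where $s_0=O(\log K)$ is a fixed positive integer.

\emph{Claims.} For an integer $s$, the \emph{claim} $[m,s]$ is the statement $0\le D_m<2^s$. For $s\le0$ it says that $D_m=0$. The players keep a common tree of recorded claims, some of which may be false. Its root is the true claim $[L,s_0]$. Every other claim $[m,s]$ has a parent $[m',s']$ with $m\le m'$, and the following property will hold:
\begin{equation}\label{eq:inherit}
\text{if $[m',s']$ is true and $0\le D_m\le D_{m'}$, then $[m,s]$ is true.}
\end{equation}
Given a recorded claim $[m',s]$, new claims are recorded as its children in two ways.
\begin{itemize}
\item \emph{Copying.} Any claim $[m,s'']$ with $m\le m'$ and $s''\ge s$ may be recorded at no cost. Property \eqref{eq:inherit} is clear.
\item $\mathrm{Test}(m,s,\tau)$, for $m\le m'$ and $\tau\ge1$. The players exchange the residues of $\lfloor2^{\tau-s}U_m\rfloor$ and $\lfloor2^{\tau-s}V_m\rfloor$ modulo $2^{\tau+1}$, at a cost of $O(\tau)$ bits. If the residues differ, then $D_m\ne0$ holds with certainty. If they agree, the claim $[m,s-\tau]$ is recorded. To verify \eqref{eq:inherit}, suppose that $0\le D_m<2^s$. The two integer parts then differ by a number between $0$ and $2^\tau$. Since they agree modulo $2^{\tau+1}$, they are equal, and so $D_m<2^{s-\tau}$.
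\end{itemize}

\emph{The search.} A \emph{state} is a triple $(p,q,s)$ such that $0\le p<q\le L$, the inequality $D_q\ne0$ is known with certainty, and $[q,s]$ is recorded. Its potential is
\[
\Pi=s+\lceil\log_2(q-p)\rceil.
\]
For each power of two $k$, we define a procedure $\mathrm{Search}_k$. It maps a state $(p,q,s)$ to a state $(p',q',s')$ with $p\le p'<q'\le q$ and $s'\le s$, such that
\begin{enumerate}
\item[(i)] either $q'-p'=1$, or the potential has dropped by at least $k$;
\item[(ii)] either $p'=p$, or the claim $[p',s-2k]$ is recorded.
\end{enumerate}

$\mathrm{Search}_1$ returns its input if $q-p=1$. Otherwise it runs $\mathrm{Test}(m,s,2)$ at $m=\lfloor(p+q)/2\rfloor$. If the residues differ, it copies the claim $[m,s]$ and returns $(p,m,s)$. If they agree, it returns $(m,q,s)$. Properties (i) and (ii) hold in each case.

$\mathrm{Search}_{2k}$ runs $\mathrm{Search}_k$ twice in succession, obtaining $(p_1,q_1,s_1)$ and then $(p_2,q_2,s_2)$. The latter state satisfies (i) with $2k$ in place of $k$. If $p_2=p$, it is returned. Otherwise, property (ii) of the two calls shows that $[p_2,s_1-2k]$ is recorded if $p_2\ne p_1$, and that $[p_2,s-2k]$ is recorded if $p_2=p_1$. Since $s_1\le s$, the claim $[p_2,s-2k]$ is available in both cases, by copying. The procedure now runs $\mathrm{Test}(p_2,s-2k,2k)$.
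\begin{itemize}
\item If the residues agree, then $[p_2,s-4k]$ is recorded, and the procedure returns $(p_2,q_2,s_2)$.
\item If they differ, then $D_{p_2}\ne0$, and the procedure returns $(p,p_2,s-2k)$. This is a state, its left endpoint is $p$, and its potential is at most $\Pi-2k$.
\end{itemize}
Thus (i) and (ii) hold for $2k$. The cost of $\mathrm{Search}_{2k}$ is twice that of $\mathrm{Search}_k$ plus $O(k)$ bits. Hence $\mathrm{Search}_k$ uses $O(k\log(2k))$ bits and records $O(k)$ claims.

\emph{Completing the protocol.} Let $k=O(\log K)$ be the least power of two with $k\ge s_0+\lceil\log_2L\rceil$. The players run $\mathrm{Search}_k(0,L,s_0)$ and obtain a state $(p,q,s)$. There are three cases.
\begin{itemize}
\item If $q-p>1$, then (i) gives $s\le0$. Since $D_q\ne0$, the recorded claim $[q,s]$ is false.
\item If $q-p=1$ and $p=0$, then $q$ is a crossing.
\item If $q-p=1$ and $p>0$, then the claim $[p,s_0-2k]$ is recorded by (ii), and it says that $D_p=0$. The players evaluate $D_p$. Either $q$ is a crossing, or this claim is false.
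\end{itemize}

It remains to handle a false recorded claim. The path from the root to this claim has length $O(\log K)$. It starts at a true claim and ends at a false one. A binary search along the path uses $O(\log\log K)$ exact evaluations of $O(\log K)$ bits each. It finds a true claim $[m',s']$ with a false child $[m,s]$. By \eqref{eq:inherit}, either $D_m<0$ or $D_m>D_{m'}$. Thus $(0,m)$ or $(m,m')$ is a descent, and the players know which one from their evaluations.

By Lemma~\ref{lem:finish}, the game is solved with $O(\log K\log\log K)$ bits in total, which completes the proof.

\begin{small}
\begin{thebibliography}{99}

\bibitem{Shamir} A. Shamir, ``How to share a secret,'' \emph{Commun. ACM}, vol.~22, no.~11, 1979.

\bibitem{Hastad} J. H{\aa}stad, ``On the size of weights for threshold gates,'' \emph{SIAM J. Discrete Math.}, vol.~7, no.~3, 1994.

\bibitem{ZLLS} S. Zou, Y. Liang, L. Lai, and S. Shamai (Shitz), ``An information theoretic approach to secret sharing,'' arXiv:1404.6474, 2014.

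\bibitem{LKPS} Y. Liang, G. Kramer, H. V. Poor, and S. Shamai (Shitz), ``Compound wiretap channels,'' \emph{EURASIP J. Wireless Commun. Netw.}, 2009.

\bibitem{BW} A. Beimel and E. Weinreb, ``Monotone circuits for monotone weighted threshold functions,'' \emph{Inform. Process. Lett.}, vol.~97, no.~1, 2006.

\bibitem{Beimel} A. Beimel, ``Secret-sharing schemes: A survey,'' in \emph{Coding and Cryptology}, Lecture Notes in Computer Science, vol.~6639, 2011.

\bibitem{BTW} A. Beimel, T. Tassa, and E. Weinreb, ``Characterizing ideal weighted threshold secret sharing,'' \emph{SIAM J. Discrete Math.}, vol.~22, no.~1, 2008.

\bibitem{BHS} F. Benhamouda, S. Halevi, and L. Stambler, ``Weighted secret sharing from wiretap channels,'' in \emph{Proc. Conf. Information-Theoretic Cryptography (ITC)}, 2023.

\bibitem{FG} O. Farr\`as and M. Guiot, ``Reducing the share size of weighted threshold secret sharing schemes via Chow parameters approximation,'' in \emph{Proc. Theory of Cryptography Conf. (TCC)}, 2024.

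\bibitem{GHR} M. Goldmann, J. H{\aa}stad, and A. Razborov, ``Majority gates vs.\ general weighted threshold gates,'' \emph{Comput. Complexity}, vol.~2, 1992.

\bibitem{COS} X. Chen, I. C. Oliveira, and R. A. Servedio, ``Addition is exponentially harder than counting for shallow monotone circuits,'' in \emph{Proc. ACM Symp. Theory of Computing (STOC)}, 2017.

\bibitem{Potechin} A. Potechin, ``Bounds on monotone switching networks for directed connectivity,'' \emph{J. ACM}, vol.~64, no.~4, 2017.

\bibitem{RPRC} R. Robere, T. Pitassi, B. Rossman, and S. A. Cook, ``Exponential lower bounds for monotone span programs,'' in \emph{Proc. IEEE Symp. Foundations of Computer Science (FOCS)}, 2016.

\bibitem{Berkowitz} S. J. Berkowitz, ``On some relationships between monotone and non-monotone circuit complexity,'' Tech. Rep., University of Toronto, 1982.

\bibitem{Immerman} N. Immerman, ``Nondeterministic space is closed under complementation,'' \emph{SIAM J. Comput.}, vol.~17, no.~5, 1988.

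\bibitem{Szelepcsenyi} R. Szelepcs\'enyi, ``The method of forced enumeration for nondeterministic automata,'' \emph{Acta Inform.}, vol.~26, 1988.

\bibitem{Muroga} S. Muroga, \emph{Threshold Logic and Its Applications}. Wiley, 1971.

\bibitem{Csirmaz} L. Csirmaz, ``The size of a share must be large,'' \emph{J. Cryptology}, vol.~10, no.~4, 1997.

\bibitem{Valiant} L. G. Valiant, ``Short monotone formulae for the majority function,'' \emph{J. Algorithms}, vol.~5, no.~3, 1984.

\bibitem{KW} M. Karchmer and A. Wigderson, ``Monotone circuits for connectivity require super-logarithmic depth,'' \emph{SIAM J. Discrete Math.}, vol.~3, no.~2, 1990.

\bibitem{BH} G. S. Brodal and T. Husfeldt, ``A communication complexity proof that symmetric functions have logarithmic depth,'' BRICS Report RS-96-1, 1996.

\bibitem{FRPU} U. Feige, P. Raghavan, D. Peleg, and E. Upfal, ``Computing with noisy information,'' \emph{SIAM J. Comput.}, vol.~23, no.~5, 1994.

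\end{thebibliography}
\end{small}

\end{document}
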